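\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Equiangular Tight Frames of Prescribed Limiting Redundancy]{Equiangular Tight Frames of Prescribed Limiting Redundancy from Seidel Matrices Containing Roots of Unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and let $a,b$ be coprime positive integers. We prove that there is a Seidel matrix of $p$th roots of unity whose two eigenvalues have the form $-ah-1$ and $bh-1$, with $h>0$, if and only if $p$ does not divide $a+b$. In that case there are infinitely many. The existence statement also holds for $p=2$. Consequently, the ratios of dimension to number of vectors are dense in $[0,1]$ for equiangular tight frames built from cube roots of unity, and likewise for real equiangular tight frames. We also obtain new families of distance-regular and strongly regular graphs.
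\end{abstract}

\maketitle

\section{Introduction}

An equiangular tight frame of $n$ vectors in $\C^k$ is an optimal packing of $n$ lines. Such frames are useful in coding and in quantum information, but they are known only for special pairs $(n,k)$; see \cite{FM15}. Constructing one amounts to finding a Seidel matrix with two eigenvalues $\lambda_1<0<\lambda_2$.

Bodmann, Paulsen and Tomforde \cite{BPT09} studied the case in which the off-diagonal entries are cube roots of unity. They found arithmetic restrictions on the eigenvalues and constructed examples with $n=9^m$. In these examples the ratio $-(\lambda_1+1):(\lambda_2+1)$ is $1:1$, and $k/n$ tends to $1/2$. More matrices with this ratio, also for other roots of unity, appear in \cite{BE10,KP11,Szo13}. Other ratios arise from distance-regular covers of complete graphs \cite{CGSZ16}. A cover found by Klin and Pech \cite{KP11} gives a cube root matrix of order $45$ with ratio $1:4$. Each prime power $q\equiv2\pmod 3$ gives one of order $q^3+1$ with ratio $(q-1):1$ \cite{FJMPW19}. For $p$th roots of unity with $p\ne3$, Tremain frames give the ratio $1:2$ \cite{FJMP18}.

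The closest work to ours is that of Fickus and Jasper \cite{FJ19}, who do not restrict the entries to roots of unity. Their construction enlarges a given frame of a suitable kind to an infinite family in which $n/k$ tends to an integer, as it does for Steiner frames of fixed block size \cite{GS70,FMT12}. It requires an initial frame, and one is known only in special cases.

In this paper we determine exactly which ratios occur for cube roots of unity, and more generally which rational ratios occur for $p$th roots of unity with $p$ an odd prime. The ratio $a:b$, in lowest terms, occurs if and only if $p\nmid a+b$, and then it occurs infinitely often (Theorem~\ref{main}). It follows that the values of $k/n$ are dense in $[0,1]$. As far as we know, this density is new even for complex equiangular tight frames with unrestricted inner products. We obtain it for real frames as well.

The rest of the introduction fixes terminology and quotes two theorems. Section~2 contains the necessary condition, the main theorem, and a reduction to matrices that may have zero entries, which we call tiles. Section~3 develops weighing matrices and constructs tiles without loops. Sections~4 and~5 construct tiles with loops, and Section~6 completes the proof. Section~7 discusses graphs and examples.

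\subsection{Equiangular Tight Frames and Seidel Matrices}

An \emph{$(n,k)$-frame} is a family of $n$ vectors in $\C^k$ whose Gram matrix is a projection of rank $k$. It is \emph{equiangular} if the vectors have a common norm and the inner products of distinct vectors have a common modulus. A \emph{Seidel matrix} is a self-adjoint matrix with zero diagonal and unimodular entries elsewhere. We call it a \emph{signature matrix} if it has exactly two eigenvalues $\lambda_1<0<\lambda_2$.

If $Q$ is a signature matrix of order $n$, then $(Q-\lambda_1I)/(\lambda_2-\lambda_1)$ is the Gram matrix of an equiangular $(n,k)$-frame \cite{HP04}. The diagonal of $Q^2$ and the trace of $Q$ give
\begin{equation}\label{params}
n=1-\lambda_1\lambda_2,\qquad k=\frac{-n\lambda_1}{\lambda_2-\lambda_1}.
\end{equation}

Throughout, $p$ is a prime, $\omega=e^{2\pi i/p}$, and $\Omega=\{0,1,\omega,\dots,\omega^{p-1}\}$. An \emph{$\Omega$-matrix} is a matrix with entries in $\Omega$. A \emph{$p$th root signature matrix} is a signature matrix that is an $\Omega$-matrix. We write $J$ for an all-ones matrix.

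\subsection{Sums of Powers and Graph Decompositions}

The proof of the main theorem uses two substantial results from the literature. The first is a case of the polynomial Waring theorem.

\begin{theorem}[Kamke \cite{Kam21}]\label{kamke}
Let $f$ be a nonconstant polynomial with nonnegative integer coefficients and $f(0)=1$. There is a number $g$ such that every positive integer is a sum of at most $g$ values of $f$ at nonnegative integers.
\end{theorem}

\begin{theorem}[Theorem~1.2 of \cite{BKLO16}, for regular graphs]\label{decomp}
Let $\Gamma_0$ be an $r$-regular graph, $r\ge1$. There are $\varepsilon>0$ and $M_0$ with the following property. Suppose that a graph $\Gamma$ has $M\ge M_0$ vertices, that its degrees are multiples of $r$ and at least $(1-\varepsilon)M$, and that its number of edges is a multiple of that of $\Gamma_0$. Then the edges of $\Gamma$ can be partitioned into copies of $\Gamma_0$.
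\end{theorem}

\section{Signature matrices with a prescribed eigenvalue ratio}

In this section we state the main theorem and reduce it to the construction of two auxiliary matrices. From now on, $a$ and $b$ are coprime positive integers and $c=a+b$.

\begin{definition}
A signature matrix has \emph{type $(a,b)$} if $\lambda_1=-ah-1$ and $\lambda_2=bh-1$ for some real $h>0$.
\end{definition}

Every nontrivial cube root signature matrix has a type, because its eigenvalues are integers \cite[Proposition~3.3]{BPT09}.

\begin{proposition}\label{necessary}
If $Q$ is a $p$th root signature matrix of type $(a,b)$, then $h$ is an integer and
\begin{equation}\label{nk}
n=h(abh+b-a),\qquad k=\frac{(ah+1)(abh+b-a)}{a+b}.
\end{equation}
If $p$ is odd, then $p\nmid a+b$.
\end{proposition}

\begin{proof}
The formulas follow from \eqref{params}. The trace of $Q+I$ is $n=h(kb-(n-k)a)$, so $h$ is rational. Since $ah$ and $bh$ are algebraic integers and $\gcd(a,b)=1$, the number $h$ is an integer.

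The homomorphism $\Z[\omega]\to\F_p$ with $\omega\mapsto1$ sends $Q+I$ to the singular matrix $J$. Hence $p$ divides $\det(Q+I)=(-a)^{n-k}b^kh^n$. If $p\mid c$, then $p\nmid ab$, so $p\mid h$. Now \eqref{nk} gives $0\equiv ck\equiv b-a\equiv2b\pmod p$, which forces $p=2$.
\end{proof}

Our main result says that there is no other obstruction.

\begin{theorem}\label{main}
Let $p$ be a prime and let $a,b$ be coprime positive integers. If $p\nmid a+b$, then $p$th root signature matrices of type $(a,b)$ exist for infinitely many $h$. Hence, for odd $p$, the following are equivalent:
\begin{itemize}
\item[(a)] there is a $p$th root signature matrix of type $(a,b)$;
\item[(b)] there are such matrices of arbitrarily large order;
\item[(c)] $p$ does not divide $a+b$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{dense}
For each prime $p$, the ratios $k/n$ of the equiangular $(n,k)$-frames with $p$th root signature matrices are dense in $[0,1]$. In particular, this holds for cube roots of unity and for real frames.
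\end{corollary}

\begin{proof}
By \eqref{nk}, $k/n\to a/c$ as $h\to\infty$. The fractions in $(0,1)$ with denominator prime to $p$ are dense.
\end{proof}

\begin{definition}
Let $\tau$ be a positive integer. A \emph{$\tau$-tile} is a self-adjoint $\Omega$-matrix $W$ with diagonal entries in $\{0,1\}$ and eigenvalues in $\{-a\tau,b\tau\}$. An index $x$ with $W_{xx}=1$ is a \emph{loop}. The \emph{graph} of $W$ joins distinct indices $x,y$ when $W_{xy}\ne0$.
\end{definition}

We shall use the following elementary fact several times:
\begin{equation}\label{sidon}
\begin{gathered}
\text{if $\nu\ge2^{v+1}$, then the numbers $2^x-2^y$, for $x\ne y$ in $\{1,\dots,v\}$,}\\
\text{are distinct and nonzero modulo $\nu$.}
\end{gathered}
\end{equation}

The next result extends the design and Hadamard matrix construction of \cite{GS70,FMT12}, with tiles in place of the blocks of a design. The idea of inserting a second ingredient into that construction comes from \cite{FJMP18,FJ19}. By a \emph{Hadamard matrix} of order $q$ we always mean a $q\times q$ $\Omega$-matrix $H$ with $HH^*=qI$.

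\begin{proposition}\label{assembly}
Let $W_0$ be a $\tau$-tile of order $v_0$ without loops, and let $W_1$ be a $\tau$-tile of order $v_1$ with $\ell\ge1$ loops. Let $q$ be the order of a Hadamard matrix, put $h=\tau q$ and $M=\tau(abh+b-a)$, and suppose that
\begin{equation}\label{divis}
\ell\mid M,\qquad v_0\mid Mq-v_1M/\ell .
\end{equation}
If $q$ is sufficiently large, there is a $p$th root signature matrix with eigenvalues $-ah-1$ and $bh-1$.
\end{proposition}

\begin{proof}
Put $r=ab\tau^2$ and $r'=r+(b-a)\tau-1$. A $\tau$-tile satisfies $W^2=(b-a)\tau W+rI$. So in its graph each loop has degree $r'$ and each other vertex has degree $r$. Note that
\begin{equation}\label{degree}
M-1=r'+(q-1)r.
\end{equation}

Let $s=M/\ell$, and consider the complete graph on the point set $\Z_s\times\{1,\dots,\ell\}$. Number the vertices of $W_1$ so that the loops are $1,\dots,\ell$. For each $i\in\Z_s$, embed a copy of the graph of $W_1$ by $x\mapsto(i+2^x,\min(x,\ell))$. For large $q$ these copies are edge-disjoint, by \eqref{sidon}. Each point receives exactly one loop, and at most $v_1$ vertices in all.

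Delete the edges of these copies. By \eqref{degree}, a point that received $j$ vertices is left with degree $r(q-j)$. This differs from $M$ by a bounded amount, and the number of remaining edges is $\frac r2(Mq-sv_1)$. By \eqref{divis} and Theorem~\ref{decomp}, the remaining edges split into copies of the graph of $W_0$. Every point has now received exactly $q$ vertices.

Let $W$ be the direct sum of all the copies of $W_0$ and $W_1$, with indices grouped by the point that received them. Then $W$ is an $M\times M$ array of $q\times q$ blocks. Each block has exactly one nonzero entry, and in a diagonal block this entry is a $1$ on the diagonal. If $H$ is a Hadamard matrix of order $q$, it follows that every entry of $(I\otimes H)^*W(I\otimes H)$ is a $p$th root of unity and every diagonal entry is $1$. This matrix is not scalar, and its eigenvalues lie in $\{-ah,bh\}$. Subtracting $I$ gives the signature matrix.
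\end{proof}

\section{Weighing matrices and tiles without loops}

In this section we show how to turn a matrix with rather general entries into an $\Omega$-matrix, while rescaling its eigenvalues and controlling its order.

In Sections~3--6 we assume that $p\nmid c$. Let $R$ be the ring of rational numbers with denominator prime to $c$. A \emph{unit} is an element of $R^\times$, and congruences modulo powers of $c$ are taken in $R$. An element congruent to a unit modulo $c$ is a unit. By Theorem~\ref{kamke} with $f(x)=(pcx+1)^{2(p-1)}$, we may fix a power of two $g$ such that
\begin{equation}\label{waring}
\begin{gathered}
\text{every positive integer is a sum of at most $g$ numbers $s^{2(p-1)}$}\\
\text{with $s$ a positive integer prime to $pc$.}
\end{gathered}
\end{equation}

A \emph{weighing matrix of weight $w$} is a square $\Omega$-matrix $N$ with $NN^*=wI$. Tensor products multiply weights and orders. Direct sums allow us to replace the order by any multiple. Our basic examples are classical; compare \cite{Ber78}.

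\begin{lemma}\label{flexible}
If $s$ is a positive integer prime to $p$, there is a weighing matrix of weight $s^{2(p-1)}$ whose order is a power of $c$.
\end{lemma}

\begin{proof}
Let $q\equiv1\pmod p$ be a prime power, and let $\chi$ be a character of $\F_q^\times$ of order $p$, with $\chi(0)=0$. Put $N_{xy}=\chi(x\cdot y)$, where $x,y$ run over representatives of the lines in $\F_q^d$. For $x\ne x'$, the inner product of the corresponding rows is
\[
\frac1{q-1}\sum_{y\in\F_q^d}\chi(x\cdot y)\overline{\chi(x'\cdot y)}=0 .
\]
So $N$ has weight $q^{d-1}$ and order $(q^d-1)/(q-1)$. The case $d=3$ and the tensor square of the case $d=2$ have weight $q^2$ and the coprime orders $q^2+q+1$ and $(q+1)^2$. Their direct sums have every large order, in particular a power of $c$. Finally, $s^{2(p-1)}$ is a product of numbers $q^2$ with $q=r^{p-1}$ and $r\ne p$ prime.
\end{proof}

For odd $p$ the number $-1$ is not in $\Omega$. We obtain it from a Gauss sum, following the idea of Butson \cite{But62} and of de Launey and Dawson \cite{dLD94}.

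\begin{lemma}\label{sign}
Let $F=(\omega^{x\cdot y})_{x,y\in\F_p^2}$. For either sign there are Hadamard matrices $H_\pm,H'_\pm$ of order $p^2$ with $H_\pm^*H'_\pm=\pm pF$.
\end{lemma}

\begin{proof}
Let $\theta$ be the quadratic form $z_1z_2$ for the plus sign, and the norm form of $\F_{p^2}$ for the minus sign. Then $\sum_z\omega^{\theta(z)}=\pm p$, and $\beta(x,y)=\theta(x+y)-\theta(x)-\theta(y)$ is nondegenerate. The matrices $H_{zx}=\omega^{\beta(z,x)-\theta(x)}$ and $H'_{zy}=\omega^{\theta(z+y)}$ are Hadamard, and
\[
(H^*H')_{xy}=\sum_z\omega^{\theta(z+y-x)+\beta(x,y)}=\pm p\,\omega^{\beta(x,y)}.
\]
It remains to permute the columns of $H'$.
\end{proof}

\begin{proposition}\label{weights}
There is a Hadamard matrix of order $2p^2$. There is also a positive integer $P$, prime to $c$, with $p\mid P$ and $2\mid cP$, that has the following property. For every nonzero multiple $m$ of $P$ there are weighing matrices $N,N'$ of a common order $Pc^j$ such that $N^*N'/m$ is an $\Omega$-matrix. Both have weight $m$ if $m>0$, and weight $-pm$ if $m<0$.
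\end{proposition}

\begin{proof}
Let $N_1,N_2$ have weights $w_1,w_2\ge0$ and orders $\nu_1,\nu_2$. By Lemma~\ref{sign}, the two block rows of
\[
\begin{pmatrix}
N_1\otimes I\otimes H_+^*& I\otimes N_2\otimes H_-^*\\
I\otimes N_2^*\otimes (H'_+)^*& N_1^*\otimes I\otimes (H'_-)^*
\end{pmatrix}
\]
are orthogonal. So this matrix has weight $p^2(w_1+w_2)$ and order $2p^2\nu_1\nu_2$. Taking $N_1=N_2=(1)$ proves the first claim.

Write $g=2^i$. Express a positive integer $w$ as in \eqref{waring}, padding with zeros to obtain $g$ terms. Lemma~\ref{flexible} and $i$ rounds of the preceding construction give weight $p^{2i}w$ and order $(2p^2)^{g-1}$ times a power of $c$.

Let $P$ be the largest divisor of $(2p^2)^{g+1}$ prime to $c$. If $m>0$, take $N=N'$ of weight $m$. If $m<0$, take $N_0$ of weight $-m/p$, and put $N=N_0\otimes H_-$ and $N'=N_0\otimes H'_-$. In both cases the order divides some $Pc^j$.
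\end{proof}

It is essential for us that $P$ does not depend on $m$.

\begin{proposition}\label{flatten}
Let $W$ be a self-adjoint $v\times v$ matrix with zero diagonal, and let $u_1,\dots,u_v$ be positive units. Call a pair $(\rho,\nu)$ \emph{good} if there is a unitary $U=U_1\oplus\dots\oplus U_v$, with blocks of order $\nu$, such that
\[
\rho\,U^*(W\otimes I_\nu)U\qquad\text{and all}\qquad\sqrt{\rho u_x}\,U_x
\]
are $\Omega$-matrices.
\begin{itemize}
\item[(a)] Suppose that for each pair $\{x,y\}$ with $W_{xy}\ne0$ there is a multiple $m_{xy}$ of $P$, prime to $c$, with $m_{xy}W_{xy}/\sqrt{u_xu_y}\in\Omega$. Then there is a positive integer $\rho_0$ prime to $c$ such that, for every positive multiple $\rho$ of $\rho_0$, some pair $(\rho,P^{v^2}c^j)$ is good.
\item[(b)] Suppose that all $u_x=1$ and that the entries of $W$ lie in $\Omega\cup m^{-1}\Omega$, where $m=s^{2(p-1)}$ and $p\nmid s$. Then some pair $(m^v,c^j)$ is good.
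\end{itemize}
\end{proposition}

\begin{proof}
(a) We define matrices $N_1,\dots,N_v$ as tensor products over a common set of factors. Each pair $\{x,y\}$ with $W_{xy}\ne0$ contributes one factor. In it, $N_x$ and $N_y$ carry the two matrices that Proposition~\ref{weights} gives for $m_{xy}$, and every other $N_z$ carries the identity. Let $w_x$ be the weight of $N_x$ so far. It is prime to $c$, so there is a positive integer $\rho_0$ prime to $c$ with $\rho_0u_x/w_x\in P\Z$ for all $x$.

Each index $x$ now contributes one further factor, in which $N_x$ carries a weighing matrix of weight $\rho u_x/w_x$ and the others carry the identity. There are at most $v^2$ factors, so after tensoring with an identity the order is $P^{v^2}c^j$.

The weight of $N_x$ is now $\rho u_x$, so $U_x=N_x/\sqrt{\rho u_x}$ is unitary. If $W_{xy}\ne0$, then in every factor except that of $\{x,y\}$, at least one of $N_x,N_y$ carries the identity. Hence $N_x^*N_y/m_{xy}$ is an $\Omega$-matrix, and so is
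\[
\rho W_{xy}U_x^*U_y=\frac{m_{xy}W_{xy}}{\sqrt{u_xu_y}}\cdot\frac{N_x^*N_y}{m_{xy}}.
\]

(b) Repeat the construction with $\rho=m^v$. Only the pairs with $W_{xy}\notin\Omega$ need a factor, and in it $N_x$ and $N_y$ carry the same matrix of weight $m$. All the required weights are powers of $m$, so Lemma~\ref{flexible} supplies all the matrices.
\end{proof}

\begin{corollary}\label{loopless}
There is a positive multiple $t_0$ of $P$, prime to $c$, such that for every positive multiple $\tau$ of $t_0$ there is a $\tau$-tile without loops of some order $t_0c^j$.
\end{corollary}

\begin{proof}
On the exterior algebra of $\R^c$, let $\partial$ be contraction with the all-ones vector. Then $\partial^2=0$ and $\partial\partial^*+\partial^*\partial=cI$, so $(\partial^*\partial)^2=c\,\partial^*\partial$. In the standard basis of $\bigwedge^a\R^c$, the matrix $W=\partial^*\partial-aI$ has zero diagonal, entries in $\{0,\pm1\}$, and eigenvalues in $\{-a,b\}$. Apply Proposition~\ref{flatten}(a) with $u_x=P$, $m_{xy}=PW_{xy}$ and $\rho=\tau$, and put $t_0=\rho_0P^{v^2}$, where $v=\binom ca$.
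\end{proof}

We finish with a way to conjugate a matrix so that no sums are formed from its off-diagonal entries.

\begin{lemma}\label{spread}
Let $W$ be a self-adjoint $v\times v$ matrix with diagonal part $D$, let $U$ be a $v\times v$ unitary, and let $\nu\ge2^{v+1}$. Then $W\otimes I_\nu$ is unitarily equivalent to a $\nu\times\nu$ array of $v\times v$ blocks in which
\begin{itemize}
\item[(a)] every diagonal block is $U^*DU$;
\item[(b)] every other block is zero or equals $(\overline{U_{xy}}\,W_{xx'}U_{x'y'})_{y,y'}$ for a single pair $x\ne x'$.
\end{itemize}
The $\nu$ copies of the $x$th basis vector are carried to the conjugate of row $x$ of $U$, placed in each of the $\nu$ block positions.
\end{lemma}

\begin{proof}
For $i,j\in\Z_\nu$, let $\widetilde U_{(x,i),(y,j)}$ be $U_{xy}$ if $i=j+2^x$, and $0$ otherwise. This matrix is unitary. The $((y,j),(y',j'))$ entry of $\widetilde U^*(W\otimes I)\widetilde U$ is the sum of $\overline{U_{xy}}W_{xx'}U_{x'y'}$ over all $x,x'$ with $2^x-2^{x'}=j'-j$ in $\Z_\nu$. Now use \eqref{sidon}. The last claim is immediate from the definition of $\widetilde U$.
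\end{proof}

\section{Rational matrices with a prescribed diagonal}

In this section we construct multiples of projections whose diagonal contains a given list and whose other entries are arithmetically controlled. Let $t$ be a large positive integer prime to $c$, and put
\[
A=at,\qquad B=bt,\qquad C=ct.
\]
\emph{Bounded} means bounded independently of $t$. If $c$ is odd, then $2R=R$. If $c$ is even, then $A$ and $B$ are odd. In both cases $c^2R\subseteq2cR$, and $A+z\in2R$ for every unit $z$.

\begin{definition}
A real symmetric matrix $G$ is \emph{tame} if $G^2=CG$ and its off-diagonal entries lie in $2R^\times\cup\{0\}$. Given lists $\delta$ and $f$, a tame matrix \emph{realizes} $(\delta;f)$ if its diagonal consists of $2^e$ copies of $\delta$ and $2^e$ copies of $f$, for some $e$, and the principal submatrix on all the copies of $\delta$ is diagonal.
\end{definition}

\begin{lemma}\label{roots}
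For each $\theta\in R$ with $\theta\ge0$ there is a symmetric matrix $S_\theta$ of order $2^g$, with entries in $R^\times\cup\{0\}$, such that $S_\theta^2=\theta I$. For each positive integer $w$ there is a symmetric $(0,\pm1)$-matrix $T_w$ of order $2^w$ with $T_w^2=wI$.
\end{lemma}

\begin{proof}
The familiar substitution $S\mapsto\left(\begin{smallmatrix}S&rI\\ rI&-S\end{smallmatrix}\right)$ doubles the order and adds $r^2$ to the scalar $S^2$. Start from $S=(0)$. Since $\theta$ is an integer divided by the square of a unit, \eqref{waring} writes it as a sum of $g$ squares of elements of $R^\times\cup\{0\}$. For $T_w$, use $r=1$ a total of $w$ times.
\end{proof}

\begin{lemma}\label{seed}
Let $f_1,\dots,f_s\in2R$ be nonnegative with sum $C$. There is a tame $s\times s$ block matrix $G$ whose diagonal blocks are $f_iI_{2^{gs}}$. The matrix $CI-G$ is also tame.
\end{lemma}

\begin{proof}
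Let $\Xi_i$ act as $S_{f_i/2}$ on the $i$th factor of $(\R^{2^g})^{\otimes s}$, and put $G=(2\Xi_i\Xi_j)_{i,j}$. Then $G^2=CG$ because $2\sum_i\Xi_i^2=CI$. For $i\ne j$, the entries of $\Xi_i\Xi_j$ are zero or products of two units.
\end{proof}

\begin{lemma}\label{rotate}
Suppose that $(\delta;f)$ is realized by a matrix of bounded order, that $f_2-f_1\in2R^\times$, and that $\theta\in R\cap[0,1]$. Replace $f_1,f_2$ by
\[
f_1'=f_1+\theta(f_2-f_1),\qquad f_2'=f_2-\theta(f_2-f_1).
\]
Then the new pair of lists is also realized by a matrix of bounded order.
\end{lemma}

\begin{proof}
Put $S=S_{1-\theta}\otimes I$ and $S'=I\otimes S_\theta$, both of order $4^g$. The matrix $U_0=\left(\begin{smallmatrix}S&-S'\\ S'&S\end{smallmatrix}\right)$ is orthogonal, and
\[
U_0^*\begin{pmatrix}f_1I&0\\0&f_2I\end{pmatrix}U_0
=\begin{pmatrix}f_1'I&(f_2-f_1)SS'\\(f_2-f_1)SS'&f_2'I\end{pmatrix}.
\]
Take the direct sum of $4^g$ copies of the given matrix, and let $v$ be its order. Let $U$ act by copies of $U_0$ on the indices belonging to $f_1$ and $f_2$, and as the identity elsewhere. Apply Lemma~\ref{spread} with $\nu=2^{v+1}$. The result is tame, since $U$ and $SS'$ have entries in $R^\times\cup\{0\}$. Its submatrix on the copies of $\delta$ is still diagonal, since $U$ is the identity there.
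\end{proof}

The next proof adapts the method of adjusting a diagonal by successive plane rotations \cite{CL83}.

\begin{proposition}\label{supply}
Fix $r$ with $rc$ even. Let $t$ be sufficiently large, and let $\delta_1,\dots,\delta_r\in2R$ satisfy $|\delta_j-A|\le t/2$ and $\sum_j\delta_j\in2t\Z$. Then a matrix of bounded order realizes $(\delta;f)$, where $f$ consists of equally many entries $A-1$ and $A+1$.
\end{proposition}

\begin{proof}
A \emph{couple} with \emph{offset} $z\in c^2R$ is the pair of numbers $A+z\pm1$. Both lie in $2R$. We first realize a list of couples whose offsets sum to zero.

Put $\delta_0=0$. Choose bounded integers $s_0,\dots,s_r,s'\ge c$ with
\[
s_jA\equiv\frac{C-\delta_j}2,\qquad s'B\equiv\frac C2\pmod{c^2}.
\]
The number
\[
\Delta=\sum_{j=0}^r\Bigl(\frac{C-\delta_j}{2}-s_jA\Bigr)+\Bigl(s'B-\frac C2\Bigr)
\]
lies in $c^2R$. By the hypotheses it also lies in $t\Z$. So $\Delta/(c^2t)$ is a bounded integer. Adding $ic^2$ to $s_0$ and $i'c^2$ to $s'$ changes this integer by $bi'-ai$. Since $\gcd(a,b)=1$, we can arrange $\Delta=0$ with bounded $i,i'\ge0$.

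Write $(C-\delta_j)/2$ as a sum of $s_j$ elements of $A+c^2R$, each at bounded distance from their mean. To do so, choose all but one of them in $A+c^2\Z$; the congruence takes care of the last. The mean lies between $t/(4s_j)$ and $t/2$, so for large $t$ the summands lie in $[1,A-2]$. Thus $C$ is the sum of $\delta_j$ and the entries of $s_j$ nonnegative couples with offsets at most $-2$. Apply Lemma~\ref{seed} to each such sum, omitting $\delta_0$.

Do the same with $s'$, $B$, $0$ in place of $s_j$, $A$, $\delta_j$, and replace the resulting matrix $G$ by $CI-G$. This gives $s'$ couples with offsets at least $2$. A direct sum of copies of all these matrices realizes $(\delta;f)$, where $f$ is a bounded list of couples. Their offsets have modulus at least $2$ and sum to $\Delta=0$.

Now take two couples with offsets $z,z'$, where $zz'<0$ and $|z'|\ge2$. For each $\epsilon=\pm1$, apply Lemma~\ref{rotate} with
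\[
f_1=A+z+\epsilon,\qquad f_2=A+z'-\epsilon,\qquad\theta=\frac{-z}{z'-2\epsilon-z}.
\]
The denominator is $f_2-f_1$. It lies in $2R^\times$ because $z,z'\in2cR$, and so $\theta\in R$. Also $0\le\theta\le1$, because $z'-2\epsilon$ is zero or has the sign of $-z$. The outcome is two couples with offsets $0$ and $z+z'$.

If $z+z'\ne0$, some untouched couple has an offset of the opposite sign, and we continue with these two. If $z+z'=0$, we continue with two untouched couples of opposite signs, if any remain. After a bounded number of steps all offsets are zero.
\end{proof}

\section{Tiles with loops}

In this section we construct the second tile required by Proposition~\ref{assembly}. We first build a matrix of bounded order with zero diagonal that has two unwanted eigenvalues besides $-A$ and $B$. One of them is then removed by joining its eigenvectors in large complete graphs, and the other by attaching loops to its eigenvectors. The size of these complete graphs is proportional to $t$. This lets $t$ absorb all bounded multiplicities, which gives the control on the number of loops that \eqref{divis} demands.

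\subsection{Choice of constants}

Put
\[
\Lambda=(c-1)at_0P^3,\qquad \sigma=\frac2{c-1},\qquad X=A+1,\qquad Y=B-1.
\]
Note that $\Lambda$ is prime to $c$. The unwanted eigenvalues will be $\eta_1-A$ and $\eta_2-A$, where $\eta_1=Y$ and $\eta_2=\sigma$. We have
\begin{equation}\label{alphabeta}
A-\eta_i=\alpha Y+\beta,\qquad
(\alpha,\beta)=\begin{cases}\bigl(\frac{a-b}b,\frac ab\bigr)&\text{if }i=1,\\[2pt]
\bigl(\frac ab,\frac ab-\sigma\bigr)&\text{if }i=2.\end{cases}
\end{equation}
Here $\alpha\in R$. Also $\beta$ is a unit, being congruent to $-1$ or $1$ modulo $c$.

\begin{lemma}\label{squares}
Let $\gamma\in c^4R$ and let $\zeta$ be a unit. There are multiples $L$ of $\Lambda$, of arbitrarily large modulus, such that $L\zeta\equiv1\pmod c$ and $1+\gamma L/2$ is the square of an integer congruent to $1$ modulo $c\Lambda$.
\end{lemma}

\begin{proof}
Since $\gamma/8\in cR$, there are arbitrarily large multiples $l$ of $\Lambda$ with $l\zeta\equiv1\pmod c$ for which $x=\gamma l/8$ lies in $c\Lambda\Z$. Put $L=l(1+x)$. Then $1+\gamma L/2=(1+2x)^2$.
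\end{proof}

For each $i\in\{1,2\}$ we make the following choices, none of which depends on $t$. Take a multiple $L_0$ of $\Lambda$ with $L_0\beta\equiv1\pmod{c^4}$, and put $\zeta=1/L_0$. Apply Lemma~\ref{squares} to $\gamma_1=\alpha c^4$ and $\gamma_2=\beta-\zeta$, obtaining $L_1,L_2$ with $|L_1|\ge8b$. Put
\[
w_1=1+\gamma_1L_1/2,\qquad w_2=1+\gamma_2L_2/2,\qquad w^{(i)}=w_1w_2 .
\]
For the rest of the section, $t$ is a sufficiently large solution of
\begin{equation}\label{tcong}
bt\equiv1+c^4\pmod{c^5},\qquad at\equiv-1\pmod{w^{(1)}},\qquad t_0\mid t.
\end{equation}
The three moduli are pairwise coprime and $w^{(1)}$ is prime to $a$, so solutions exist. Since $P\mid t_0$, we may also require $t$ to be divisible by any given power of $P$. Write $Y=c^4Y_0$, so that $Y_0\equiv1\pmod c$ and $p\nmid Y_0$.

\subsection{A matrix with two additional eigenvalues}

Call a unit \emph{light} if it has the form $Y_0/d$ with $d\in\Lambda\Z$.

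\begin{lemma}\label{tree}
For $i=1,2$ there is a diagonal matrix $D_i$, of even order independent of $t$, whose first entry is $\eta_i$ and whose other entries lie in $2R$ and within $t/2$ of $A$. There is also an orthogonal matrix $U_i$ such that:
\begin{itemize}
\item[(a)] $\sqrt2\,U_i$ and $U_i^*D_iU_i-AI$ have entries in $R^\times\cup\{0\}$, and the latter has zero diagonal;
\item[(b)] the nonzero entries in the first row of $U_i$ equal $(2w^{(i)})^{-1/2}$;
\item[(c)] the nonzero entries of $U_i^*D_iU_i-AI$ with both indices in the support of that row are light.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a symmetric matrix $G$ and an index $x$ with $G_{xx}=f$. To \emph{expand $x$ by $(w,\kappa)$}, take the direct sum of $G$ with $(f+w\kappa)I_{2^w-1}$, and conjugate by $T_w/\sqrt w$ on $x$ and the new indices. If $\phi$ is the first row of $T_w$, the entry $f$ becomes the block $(f+w\kappa)I-\kappa\phi^*\phi$. Each other entry $G_{yx}$ becomes the row $G_{yx}\phi/\sqrt w$. Call the $w$ indices in the support of $\phi$ the \emph{children} of $x$. Their diagonal entries are $f+(w-1)\kappa$.

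Put $\kappa_1=2Y_0/L_1$ and $\kappa_2=2/L_2$. Then
\[
(w_1-1)\kappa_1=\alpha Y,\qquad(w_2-1)\kappa_2=\beta-\zeta,\qquad\kappa_1\equiv\kappa_2\equiv2\zeta\pmod c .
\]
Start from the $1\times1$ matrix $(\eta_i)$, expand its index by $(w_1,\kappa_1)$, and expand each child by $(w_2,\kappa_2)$. The nonzero off-diagonal entries are now $\pm\kappa_1/w_2$ and $\pm\kappa_2$. By \eqref{alphabeta}, each diagonal entry is $A+z$, where $z=-\zeta$ for the grandchildren and $z\in\{\kappa_1-\beta,\kappa_2-\zeta\}$ for the other indices. In every case $z\equiv\pm\zeta\pmod c$, so $z$ is a unit. Since $|\kappa_1|\le t/4$, we have $|z|\le t/2$ for large $t$.

Finally, for every index with diagonal entry $A+z$, adjoin one with diagonal entry $A-z$, and conjugate by
\[
O=\frac1{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix}
\]
on this pair. The diagonal block of the pair becomes $\left(\begin{smallmatrix}A&z\\ z&A\end{smallmatrix}\right)$. Each earlier off-diagonal entry becomes a $2\times2$ block of entries half as large.

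Let $D_i$ consist of $\eta_i$ and all the adjoined entries, each of which has the form $A\pm z$. Let $U_i$ be the product of the conjugating matrices. Each operation involves only one old index. So a nonzero entry of $U_i$ is $\pm2^{-1/2}$ times a product of the units $w_1^{-1/2}$ and $w_2^{-1/2}$, possibly empty. This proves (a). After changing the signs of some columns of $U_i$, we have (b). The entries in (c) are $\pm Y_0/(L_1w_2)$, $\pm1/L_2$ and $\pm1/L_0$, which are light.
\end{proof}

We call $(W,\Phi_1,\Phi_2)$ a \emph{triple of multiplicity $\nu$} if the following hold:
\begin{itemize}
\item $W$ is self-adjoint with zero diagonal, and its order is a multiple of $2\nu$;
\item $\Phi_1$ has $2\nu$ columns, $\Phi_2$ has $(c-1)\nu$ columns, and all these columns are nonzero and mutually orthogonal;
\item $W\Phi_i=(\eta_i-A)\Phi_i$, and on the orthogonal complement of the columns, $W$ has eigenvalues in $\{-A,B\}$.
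\end{itemize}

\begin{proposition}\label{module}
There is a real triple of bounded order, with multiplicity a power of two and with orthonormal columns, such that:
\begin{itemize}
\item[(a)] the entries of $W$ lie in $R^\times\cup\{0\}$;
\item[(b)] the nonzero entries of $\Phi_i$ equal $(2w^{(i)})^{-1/2}$;
\item[(c)] the sets $\Sigma_i$ of nonzero rows of $\Phi_i$ are disjoint, $W$ vanishes on $\Sigma_1\times\Sigma_2$, and its nonzero entries on $\Sigma_i\times\Sigma_i$ are light.
\end{itemize}
\end{proposition}

\begin{proof}
Take two copies of $D_1$ and $c-1$ copies of $D_2$. Let $\delta_1,\dots,\delta_r$ be their entries other than the $c+1$ first entries. Then $r+c+1$ is even, and hence so is $rc$. By Lemma~\ref{tree}(a), the entries of each $D_i$ have mean $A$. Therefore
\[
\sum_j\delta_j=(r+c+1)A-2Y-(c-1)\sigma=(r+c+1)A-2B\in2t\Z .
\]
Proposition~\ref{supply} gives a tame matrix containing $2^e$ copies of $\delta$. Let $G$ be its direct sum with the diagonal matrix formed by $2^e$ copies of the omitted first entries.

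After reordering, the diagonal part of $G$ is a direct sum of copies of $D_1$, $D_2$ and $\diag(A+1,A-1)$. Each kind occurs a multiple of $2^e$ times. Let $U$ be the corresponding direct sum of copies of $U_1$, $U_2$ and $O$. Apply Lemma~\ref{spread} to $G$ and $U$, with $\nu$ the least permitted power of two, and subtract $AI$ to obtain $W$.

The basis vectors of the entries $\eta_i$ are eigenvectors of $G$. They are carried to copies of the first row of $U_i$, which we take as the columns of $\Phi_i$. This gives a triple satisfying (b). The entries in Lemma~\ref{spread}(b) are zero or lie in $2^{-1/2}\cdot2R^\times\cdot2^{-1/2}$, so (a) holds. Those entries vanish when both indices come from copies of $D_1$ or $D_2$, because $G$ is diagonal on the union of these copies. Thus (c) follows from Lemma~\ref{tree}(c).
\end{proof}

\subsection{Removing the additional eigenvalues}

\begin{theorem}\label{looped}
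Let $\xi$ be a unit and let $E\ge1$. There are a positive multiple $\tau$ of $t_0$ with $\tau\equiv\xi\pmod{c^E}$, and a $\tau$-tile whose order is a multiple of $t_0$ and whose number of loops is $\tau$ times a power of $c$.
\end{theorem}

\begin{proof}
\emph{Step 1: passing to roots of unity.}
With $\varphi$ denoting Euler's function, put
\[
m=(Y_0w^{(2)})^{2(p-1)\varphi(c^E)},\qquad u^{(1)}=\frac{Y_0}{P^2},\qquad u^{(2)}=\frac{m}{(c-1)w^{(2)}} .
\]
Then $m\equiv1\pmod{c^E}$, and $m$ has the form required in Proposition~\ref{flatten}(b). Each $u^{(i)}$ is a positive unit, and its quotient by any light unit lies in $P\Z$.

Take the triple of Proposition~\ref{module} and tensor its three matrices with $I_{2^g}$. Conjugate $W$ by the block diagonal orthogonal matrix with block $S_{u^{(i)}}/\sqrt{u^{(i)}}$ at each index of $\Sigma_i$ and the identity elsewhere. This matrix preserves the column space of each $\Phi_i$, so we still have a triple, and we keep the notation $\Sigma_i$. The only entries that change are those between $\Sigma_i$ and the complement of $\Sigma_1\cup\Sigma_2$. They now lie in $\sqrt{u^{(i)}}R^\times\cup\{0\}$.

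Put $u_x=u^{(i)}$ on $\Sigma_i$ and $u_x=d^2$ elsewhere, where $d$ is a positive integer prime to $c$. Whenever $W_{xy}\ne0$, the number $m_{xy}=\sqrt{u_xu_y}/W_{xy}$ is a unit. It lies in $P\Z$ if $x,y\in\Sigma_i$, by lightness. In all other cases it contains a factor $d$, so it lies in $P\Z$ for a suitable choice of $d$.

Apply Proposition~\ref{flatten}(a) with a multiple $\rho$ of $P\rho_0$ satisfying $\rho t\equiv\xi\pmod{c^E}$. Replace $W$ by $U^*(W\otimes I)U$, and $\Phi_i$ by
\[
\Psi_i=\sqrt{2w^{(i)}u^{(i)}}\;U^*(\Phi_i\otimes I).
\]
The nonzero blocks of $\sqrt\rho\,\Psi_i$ are the $\Omega$-matrices $\sqrt{\rho u_x}\,U_x^*$. By \eqref{tcong}, the number
\[
\frac{XY}{2w^{(1)}u^{(1)}}=\frac X{w^{(1)}}\cdot\frac{c^4P}2\cdot P
\]
is a multiple of $P$. Let $N$ be a weighing matrix of this weight from Proposition~\ref{weights}, and pass to $(W\otimes I,\Psi_1\otimes N,\Psi_2\otimes I)$. After renaming, we have a triple in which
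\begin{equation}\label{flat}
\begin{gathered}
\rho W,\ \sqrt\rho\,\Psi_1\text{ and }\sqrt\rho\,\Psi_2\text{ are $\Omega$-matrices},\\
\Psi_1^*\Psi_1=XY\,I,\qquad\Psi_2^*\Psi_2=\sigma m\,I .
\end{gathered}
\end{equation}

Its multiplicity $\nu$ is the product of a bounded power of $2$, a bounded power of $P$, and a power of $c$. Since $2\mid cP$, the number $2\nu$ divides $P^{e_0}c^j$ for some $j\ge1$ and some $e_0$ \emph{independent of $t$}. We take $t$ to be divisible by $P^{e_0}$ from the outset. After tensoring the triple with an identity matrix, we may then assume that $2\nu=tc^j$.

\smallskip
\emph{Step 2: removing the eigenvalue $\sigma-A$.}
The matrix $\Psi_2$ has $c^{j-1}C/\sigma$ columns $\psi_1,\psi_2,\dots$. Divide them into classes of size $C/\sigma=t\binom c2$. Let $Z$ be a cyclic shift matrix whose order is a large power of $c$, and put
\[
W'=W\otimes I+\frac1m\sum\psi_x\psi_y^*\otimes Z^{2^x-2^y},
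\]
where the sum is over ordered pairs $x\ne y$ in a common class. By \eqref{sidon}, the terms have disjoint supports. So $W'$ has zero diagonal, and by \eqref{flat} the entries of $\rho W'$ lie in $\Omega\cup m^{-1}\Omega$.

Fix a class and a standard basis vector $\mathbf e$. On the vectors $\psi_x\otimes Z^{2^x}\mathbf e$, with $x$ in the class, $W'$ acts as
\[
(\sigma-A)I+\sigma(J-I)=\sigma J-AI .
\]
This matrix has order $C/\sigma$, so its eigenvalues are $-A$ and $B$. These vectors together span the column space of $\Psi_2\otimes I$. On its orthogonal complement, $W'$ agrees with $W\otimes I$.

Apply Proposition~\ref{flatten}(b) to $\rho W'$, whose order we call $v$. Put
\[
\rho'=\rho m^v,\qquad W''=U^*(W'\otimes I)U,\qquad\Psi=U^*(\Psi_1\otimes I\otimes I).
\]
Then $\rho'W''$ and $\sqrt{\rho'}\,\Psi$ are $\Omega$-matrices, and $W''$ has zero diagonal and order divisible by $t$. We have $\Psi^*\Psi=XY\,I$ and $W''\Psi=(Y-A)\Psi$, and the remaining eigenvalues of $W''$ lie in $\{-A,B\}$. The number of columns of $\Psi$ is $tc^l$ for some $l$. By taking direct sums we may make $l$ as large as we wish.

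\smallskip
\emph{Step 3: attaching the loops.}
Let $N$ be a weighing matrix of weight $\rho'$, and let $s$ be its order. For large $l$, Corollary~\ref{loopless} gives a $t$-tile $W_0$ without loops of order $(s-1)tc^l$. Put
\[
\widehat W=\begin{pmatrix}I&\Psi^*\\ \Psi&W''\end{pmatrix}\oplus W_0 .
\]
A basis vector of the block $I$ and the corresponding column of $\Psi$ span an invariant plane. On it, $\widehat W$ acts as
\[
\begin{pmatrix}1&\sqrt{XY}\\ \sqrt{XY}&Y-A\end{pmatrix},
\]
which has trace $B-A$ and determinant $-AB$. So all eigenvalues of $\widehat W$ lie in $\{-A,B\}$.

Form $tc^l$ disjoint groups, each consisting of one index of the block $I$ and $s-1$ indices of $W_0$. Let $U$ act as $N/\sqrt{\rho'}$ on each group and as the identity on the indices of $W''$. Apply Lemma~\ref{spread} to $\widehat W$ and $U$, with $\nu$ a large power $c^{l'}$, and multiply the result by $\rho'$.

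An off-diagonal entry $\widehat W_{xx'}$ lies in $\Omega$, $\Omega/\sqrt{\rho'}$ or $\Omega/\rho'$, according as two, one or none of $x,x'$ are in groups. Hence the blocks in Lemma~\ref{spread}(b) become $\Omega$-matrices. In the diagonal blocks, each group contributes $\phi^*\phi$ for a row $\phi$ of $N$, and all other entries are zero. The matrix $\phi^*\phi$ is an $\Omega$-matrix whose diagonal has $\rho'$ ones and otherwise zeros.

We have therefore obtained a $\tau$-tile with $\tau=\rho't\equiv\xi\pmod{c^E}$. It has $\tau c^{l+l'}$ loops, and its order is a multiple of $t$, hence of $t_0$.
\end{proof}

\section{Signature matrices of every admissible type}

It remains to find Hadamard matrices whose orders satisfy \eqref{divis}.

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{necessary}, only existence needs proof. The case $a=b=1$ is known \cite{BPT09,BE10}. Explicitly, the matrix with entries $\omega^{x\cdot y'-x'\cdot y}$, indexed by $(x,y),(x',y')\in\F_p^j\times\F_p^j$, is self-adjoint with diagonal $1$ and square $p^{2j}I$, and we subtract $I$.

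Let $a\ne b$, and write $a-b=2^id$ with $d$ odd. Then $d$ is prime to $c$. Put $q_0=(2p^2)^i$ and
\[
\xi=\frac{a-b}{abq_0}=\frac d{abp^{2i}}\in R^\times .
\]
Choose $e\ge1$ with $p^e\equiv1\pmod{c^2}$. For each prime $r\mid c$, let $r^{e_r}$ be the exact power of $r$ dividing $p^e-1$, and let $E=\max_re_r$.

Theorem~\ref{looped} gives $\tau\equiv\xi\pmod{c^E}$ and a $\tau$-tile with $\ell=\tau c^{j_1}$ loops and order $v_1$, where $t_0$ divides both $\tau$ and $v_1$. Corollary~\ref{loopless} gives a $\tau$-tile without loops of order $v_0=t_0c^{j_0}$.

We claim that
\begin{equation}\label{last}
p^{el}\tau\equiv\xi\pmod{c^{j_0+j_1}}
\end{equation}
for infinitely many $l\ge0$. Let $r\mid c$ be prime. Since $e_r\ge2$, the powers of $p^e$ modulo a high power of $r$ form the group of all residues congruent to $1$ modulo $r^{e_r}$. This is an $r$-group, and it contains $\xi/\tau$. So the $r$-part of \eqref{last} holds on a residue class of $l$ modulo a power of $r$. The Chinese remainder theorem proves the claim.

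For such $l$, put $q=q_0p^{el}$ and $h=\tau q$. A Hadamard matrix of order $q$ is obtained by tensoring Fourier matrices of order $p$ with the matrices of order $2p^2$ from Proposition~\ref{weights}. Multiplying \eqref{last} by $abq_0$ shows that $c^{j_0+j_1}$ divides $abh+b-a$. Hence, for $M=\tau(abh+b-a)$, the quotient $M/\ell$ is an integer divisible by $c^{j_0}$. So $v_0$ divides both $M$ and $v_1M/\ell$. Thus \eqref{divis} holds, and Proposition~\ref{assembly} applies when $l$ is large.
\end{proof}

\section{Graphs and examples}

\subsection{Graphs of the signature matrices}

An \emph{$(n,p,c_2)$-cover} is an antipodal distance-regular $p$-fold cover of the complete graph on $n$ vertices in which vertices at distance two have $c_2$ common neighbors.

\begin{corollary}
Let $p\nmid a+b$ and write $n=h(abh+b-a)$. For infinitely many $h$ there is an $(n,p,abh^2/p)$-cover. If $a+b$ is odd, then for infinitely many $h$ there is a strongly regular graph with parameters
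\[
\Bigl(n-1,\ \frac{abh^2}2,\ \frac{abh^2}4+\frac{(a-b)h}2,\ \frac{abh^2}4\Bigr).
\]
\end{corollary}

\begin{proof}
Put $\mu=\lambda_1+\lambda_2$. A $p$th root signature matrix with $\mu\in\Z$ and $\mu<n-2$ gives an $(n,p,(n-2-\mu)/p)$-cover \cite[Theorem~5.1]{CGSZ16}. For our matrices, $n-2-\mu=abh^2$.

For $p=2$, switch so that the off-diagonal entries of the first row are $1$. The entries $-1$ then define a strongly regular graph on the other indices, with degree $(n-2-\mu)/2$ and further eigenvalues $-(\lambda_i+1)/2$ \cite{Sei76}. These eigenvalues are $ah/2$ and $-bh/2$, and together with the degree they determine the parameters.
\end{proof}

\begin{remark}
Type $(1,K-1)$ gives the $K$-negative frames of Fickus and Jasper. In \cite{FJ19} infinitely many are obtained when $K-2$ is a prime power, when $K-1$ is a power of two, and for finitely many other $K$. Theorem~\ref{main} gives infinitely many for every $K\ge2$, and real ones for every odd $K$.
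\end{remark}

\subsection{A first example}

Sometimes small tiles are available. Let $p=3$ and $(a,b)=(1,3)$, and let $N$ be the weighing matrix of order $5$ and weight $4$ from the proof of Lemma~\ref{flexible}. Then
\[
W_0=J_4-I_4,\qquad W_1=\begin{pmatrix}I_5&N\\ N^*&I_5\end{pmatrix}
\]
are $1$-tiles, with $v_0=4$ and $v_1=\ell=10$. For $h=2\cdot3^{4j+1}$, the number $M=3h+2$ is divisible by $20$. Proposition~\ref{assembly} therefore gives cube root signature matrices with $n=h(3h+2)$ and $k=(h+1)(3h+2)/4$ for all large $j$.

Table~1 lists the types with $a+b\le5$ for cube roots of unity. The types $(1,2)$ and $(2,1)$ are impossible. Each of the others occurs infinitely often by Theorem~\ref{main}.

\medskip
\noindent\textsc{Table 1.} Types of cube root signature matrices with $a+b\le5$.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
Type & $n$ & $\lim k/n$ & Earlier examples known to us\\
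\hline\hline
$(1,1)$ & $h^2$ & $1/2$ & infinitely many \cite{BPT09}\\ \hline
$(1,3)$ & $h(3h+2)$ & $1/4$ & none\\ \hline
$(3,1)$ & $h(3h-2)$ & $3/4$ & none\\ \hline
$(1,4)$ & $h(4h+3)$ & $1/5$ & $h=3$ \cite{KP11}; compare \cite{FJ19}\\ \hline
$(2,3)$ & $h(6h+1)$ & $2/5$ & none\\ \hline
$(3,2)$ & $h(6h-1)$ & $3/5$ & none\\ \hline
$(4,1)$ & $h(4h-3)$ & $4/5$ & $h=6$ \cite{FJMPW19}\\ \hline
\end{tabular}
\end{center}

\begin{remark}
Theorem~\ref{main} determines the possible types, but not the possible $h$ within a type, and the matrices it produces are very large. In particular, it does not decide the cases $n=33,51,96,99$ in the table of \cite{BPT09}. For $p=2$ it makes no claim when $a+b$ is even.
\end{remark}

\end{document}
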